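\documentclass[a4paper,leqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title{Exact controllability of dispersive equations on tori from arbitrary open sets and directional densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which linear dispersive equations on the torus $\T^d$ can be steered by a force acting in an arbitrarily small open set. Behind this question lies a trigonometric moment problem in several variables. We prove that the moment problem with frequencies in $\Lambda\subseteq\Z^d$ is solvable on every nonempty open set if and only if $\Lambda$ has zero uniform density along each lattice direction. For $d=1$, this is contained in a classical theorem of Beurling and Kahane. We then characterize the real symbols for which exact controllability holds from every open set in some finite time, and the integer-valued symbols for which it holds in every time. As a further application, every set of frequencies without arithmetic progressions of a given length is observable from every open set.
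\end{abstract}

\section{Introduction}

A linear wave in a homogeneous periodic medium is described by its dispersion relation, a function $P:\Z^d\to\R$ which assigns a time frequency to each Fourier mode. Let $\T^d=\R^d/2\pi\Z^d$ and let $P(D)$ be the self-adjoint operator on $L^2(\T^d)$ defined by $P(D)e^{in\cdot x}=P(n)e^{in\cdot x}$. When a force $u$ acts in a nonempty open set $\omega\subseteq\T^d$, the wave solves
\begin{equation}\label{DE}\tag{DE}
\begin{cases}
i\partial_t\psi=P(D)\psi+\mathbf 1_\omega u,\qquad t\in(0,T),\\
\psi(0)=\psi_0.
\end{cases}
\end{equation}
The equation is \emph{exactly controllable from $\omega$ in time $T$} when any two states of $L^2(\T^d)$ are joined by some $u\in L^2((0,T)\times\omega)$. By duality (see \cite{TW}), this means that there exists $K>0$ such that
\begin{equation}\label{obsT}
\|\psi_0\|_{L^2(\T^d)}\le K\|e^{-itP(D)}\psi_0\|_{L^2((0,T)\times\omega)},\qquad\forall\psi_0\in L^2(\T^d).
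\end{equation}

Our goal is to determine the symbols $P$ for which $\omega$ can be chosen arbitrarily. This leads to a question on lacunary Fourier series. For $\Lambda\subseteq\Z^d$, let $L^2_\Lambda$ be the space of functions in $L^2(\T^d)$ whose Fourier coefficients vanish outside $\Lambda$. We call $\Lambda$ \emph{observable from $\omega$} when there exists $K>0$ such that
\begin{equation}\label{obs}
\|f\|_{L^2(\T^d)}\le K\|f\|_{L^2(\omega)},\qquad\forall f\in L^2_\Lambda.
\end{equation}
Which sets $\Lambda$ are observable from every nonempty open set?

In one variable, the answer follows from the extension of Ingham's inequality \cite{Ing} due to Beurling and Kahane \cite{Beu,K57}. The upper uniform density of $\Lambda$ determines the critical length of an interval of observation, and all intervals are admissible exactly when this density is zero.

In several variables, zero density is still necessary, by Landau's theorem \cite{Lan}. It is no longer sufficient, as the set $\Z\times\{0\}$ shows. Kahane \cite{K62} gave sufficient conditions based on the separation of the frequencies. Connes \cite{Con} treated lattice points on spheres. Haraux, Jaffard and Komornik \cite{Har,Jaf,Kom} obtained the controllability of the Schr\"odinger and plate equations from any open set. Other sufficient conditions come from the theory of thin sets and exclude parallelepipeds of large dimension; see Hare \cite{Hare}.

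Microlocal methods cover the Schr\"odinger equation with a potential \cite{AM} and symbols with definite Hessian \cite{AFM}. For fractional powers of the Laplacian, we refer to \cite{Mac}. More recently, Burq and Zhu \cite{BZhu} considered rough potentials and rough observation sets through a cluster decomposition of the paraboloid, and Le Balc'h and Yu \cite{LBY} obtained quantitative estimates for the free Schr\"odinger equation.

Each of these results uses a particular structure of the frequencies. To the best of our knowledge, no necessary and sufficient condition is available when $d\ge2$, either for the sets $\Lambda$ or for the symbols $P$.

\vspace{4mm}
{\noindent\bf\underline{Novelties of the work: Moment problems on the torus}}
\vspace{2mm}

\noindent
We show that the only obstructions are one-dimensional.

\begin{definition}
For $\Lambda\subseteq\Z^d$, $v\in\Z^d\setminus\{0\}$ and $J\in\N^*$, let
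$$\nu_v(\Lambda,J):=\max_{m\in\Z^d}\#\{0\le j<J:\ m+jv\in\Lambda\},\qquad D_v(\Lambda):=\inf_{J\in\N^*}\frac{\nu_v(\Lambda,J)}{J}.$$
We call $D_v(\Lambda)$ the \emph{density of $\Lambda$ in the direction $v$}. Since $\nu_v(\Lambda,J)$ is subadditive in $J$, the infimum is also the limit as $J\to\infty$.
\end{definition}

\begin{theorem}\label{main}
Let $d\ge1$ and $\Lambda\subseteq\Z^d$. The following properties are equivalent.
\begin{enumerate}
\item $D_v(\Lambda)=0$ for every $v\in\Z^d\setminus\{0\}$.
\item $\Lambda$ is observable from every nonempty open set $\omega\subseteq\T^d$.
\item For every nonempty open set $\omega\subseteq\T^d$ and every $(c_n)_{n\in\Lambda}\in\ell^2(\Lambda)$, there exists $u\in L^2(\omega)$ such that
$$c_n=\int_\omega u(x)e^{-in\cdot x}dx,\qquad\forall n\in\Lambda.$$
\end{enumerate}
\end{theorem}

No uniformity in $v$ and no rate of convergence are required in the first condition. It holds for the Gaussian primes (Remark \ref{gauss}) and, by Szemer\'edi's theorem, for the following class of sets.

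\begin{corollary}\label{AP}
Let $k\ge3$ and let $\omega\subseteq\T^d$ be open and nonempty. There exists $K>0$ such that \eqref{obs} holds for every $\Lambda\subseteq\Z^d$ containing no nonconstant arithmetic progression of length $k$.
\end{corollary}

Both statements are deduced from Theorem \ref{abstract}. For a fixed $\omega$, that theorem only asks the density to be small in finitely many directions.

Our starting point is the treatment of moment problems on compact graphs by Duca \cite{Duca}. There, the frequencies are simple zeros of an entire function $G$ which is bounded on the real axis and, for star graphs, is built from products of sines. Dividing $G$ by one vanishing factor and applying the Paley--Wiener theorem produces a biorthogonal family, whose size is governed by a lower bound for $G'$ at the zeros.

An arbitrary subset of $\Z^d$ comes with no such function. We therefore apply this construction to all the lattice points of a large cube, at an exponential cost. By counting dimensions, we combine the resulting biorthogonal functions into one function which vanishes on the relevant frequencies, but not on all their translates in a given direction $v$. A suitable translate of this function then separates the frequencies in the direction $v$. Repeating the operation for finitely many directions leaves a widely separated set, for which the problem is elementary.

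Several tools are classical. The construction of an auxiliary function by counting dimensions, and the use of its translates, come from transcendence theory and the polynomial method (see \cite{MW,Dvir}). The passage to limits of translated sets goes back to Beurling \cite{Beu}. The convolution argument of Section \ref{secobs} follows Kahane \cite{K62}.

\vspace{4mm}
{\noindent\bf\underline{Novelties of the work: Exact controllability}}
\vspace{2mm}

\noindent
For $P:\Z^d\to\R$, $\tau\in\R$, $\delta>0$ and $v\in\Z^d\setminus\{0\}$, we set
$$\Lambda_{\tau,\delta}:=\{n\in\Z^d:\ |P(n)-\tau|\le\delta\},\qquad D_v(P):=\inf_{J\in\N^*,\ \delta>0}\ \max_{\tau\in\R}\frac{\nu_v(\Lambda_{\tau,\delta},J)}{J}.$$

\begin{theorem}\label{real}
Let $P:\Z^d\to\R$ be any function. The following properties are equivalent.
\begin{enumerate}
\item For every nonempty open set $\omega$, there exists $T>0$ such that \eqref{DE} is exactly controllable from $\omega$ in time $T$.
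\item $D_v(P)=0$ for every $v\in\Z^d\setminus\{0\}$.
\end{enumerate}
\end{theorem}

When the free evolution is periodic in time, we also characterize controllability in arbitrarily short times.

\begin{theorem}\label{integer}
Let $P:\Z^d\to\Z$ be any function and let $\Lambda_P:=\{(n,-P(n)):n\in\Z^d\}$. Equation \eqref{DE} is exactly controllable from every nonempty open set in every time $T>0$ if and only if $D_w(\Lambda_P)=0$ for every $w\in\Z^{d+1}\setminus\{0\}$.
\end{theorem}

For differential operators, these conditions become algebraic.

\begin{corollary}\label{poly}
Let $P$ be a real polynomial on $\R^d$.
\begin{enumerate}
\item Equation \eqref{DE} is exactly controllable from every nonempty open set, in a time depending on the set, if and only if
$$\inf_{m\in\Z^d}\ \sum_{l\ge1}\big|(v\cdot\nabla)^lP(m)\big|>0,\qquad\forall v\in\Z^d\setminus\{0\}.$$
\item If $P$ has rational coefficients, then \eqref{DE} is exactly controllable from every nonempty open set in every time if and only if there are no $m\in\Z^d$ and $v\in\Z^d\setminus\{0\}$ such that $j\mapsto P(m+jv)$ is affine.
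\end{enumerate}
\end{corollary}

Two limitations should be noted. The observability constants are obtained by compactness and are not explicit. Moreover, we do not characterize small-time controllability for general real symbols.

\vspace{4mm}
{\noindent\bf\underline{Scheme of the work}}
\vspace{2mm}

\noindent
Section \ref{secprel} introduces null sequences and states the abstract observability result, Theorem \ref{abstract}.

\noindent
Section \ref{secentire} contains the construction of entire functions and the separation of frequencies in one direction.

\noindent
Section \ref{secproof} is devoted to the proof of Theorem \ref{abstract}.

\noindent
Section \ref{secmoment} deduces Theorem \ref{main} and Corollary \ref{AP}.

\noindent
Section \ref{secdisp} deals with \eqref{DE} and proves Theorem \ref{real}, Theorem \ref{integer} and Corollary \ref{poly}.

\noindent
Appendix \ref{app} provides the one-dimensional lemma used for the necessary conditions.

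\section{Fourier series with sparse spectrum}\label{secprel}

\subsection{Preliminaries}

We write $|x|:=\max_l|x_l|$ for $x\in\R^d$. For $0<s\le1$, the cube $Q_s:=(-s,s)^d$ is regarded both as a subset of $\R^d$ and of $\T^d$. The Fourier transform is
$$\widehat\chi(z):=\int_{\R^d}\chi(x)e^{iz\cdot x}dx.$$
For $\rho>0$, we denote by $\BB_\rho$ the space of entire functions $F$ on $\C^d$ such that, for some $C>0$,
$$|F(z)|\le Ce^{\rho(|\Imm z_1|+\dots+|\Imm z_d|)},\qquad\forall z\in\C^d.$$
Its elements are bounded on $\R^d$, and the space is invariant under translations.

\begin{definition}
A bounded sequence $a:\Z^d\to\C$ is \emph{$s$-null} when
$$\sum_{n\in\Z^d}a(n)\widehat\chi(n)=0,\qquad\forall\chi\in C_c^\infty(Q_s).$$
In other words, the distribution $\sum_na(n)e^{in\cdot x}$ vanishes on $Q_s$.
\end{definition}

\begin{lemma}\label{stab}
Let $0<\rho<s\le1$.
\begin{enumerate}
\item The translates $a(\cdot+m)$, $m\in\Z^d$, of an $s$-null sequence are $s$-null.
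\item A pointwise limit of uniformly bounded $s$-null sequences is $s$-null.
\item If $a$ is $s$-null and $F\in\BB_\rho$, then $(a(n)F(n))_{n\in\Z^d}$ is $(s-\rho)$-null.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, $\widehat\chi(\cdot-m)$ is the Fourier transform of $\chi e^{-im\cdot x}$. The second follows by dominated convergence. For the third, let $\chi\in C_c^\infty(Q_{s-\rho})$. By the Paley--Wiener theorem, $F\widehat\chi$ is the Fourier transform of a function in $C_c^\infty(Q_s)$.
\end{proof}

For $S,S'\subseteq\Z^d$, we write $S'\preceq S$ when every finite subset of $S'$ has a translate contained in $S$. This relation is transitive. We say that $S$ is \emph{$v$-free} when no two points of $S$ differ by $v$. If $S'\preceq S$, then
\begin{equation}\label{inherit}
\nu_v(S',J)\le\nu_v(S,J),\qquad\text{and}\qquad S\text{ is $v$-free}\ \Longrightarrow\ S'\text{ is $v$-free}.
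\end{equation}

\subsection{Abstract observability result}

\begin{theorem}\label{abstract}
For every $d\ge1$, there exist $c_d>0$ and $C_d\ge1$ with the following property. For every $0<r\le1$ and $J\in\N^*$, there exists $K=K(d,r,J)$ such that, whenever $\Lambda\subseteq\Z^d$ satisfies
\begin{equation}\label{sparse}
\nu_v(\Lambda,J)\le c_d\,r^{2(d+1)^2}J,\qquad\forall v\in\Z^d,\quad 0<|v|\le C_d/r,
\end{equation}
one has
$$\|f\|_{L^2(\T^d)}\le K\|f\|_{L^2(x_0+Q_r)},\qquad\forall f\in L^2_\Lambda,\quad\forall x_0\in\T^d.$$
\end{theorem}

\begin{proof}
The proof is given in Section \ref{secproof}.
\end{proof}

\begin{remark}\label{commonJ}
Subadditivity gives $\nu_v(\Lambda,kJ)\le k\,\nu_v(\Lambda,J)$. Hence, if the inequality in \eqref{sparse} holds for each $v$ with its own integer $J_v$, then it holds for all these $v$ with $J=\prod_vJ_v$. In particular, $\Lambda$ is observable from $Q_r$ as soon as $D_v(\Lambda)<c_dr^{2(d+1)^2}$ for $0<|v|\le C_d/r$. Conversely, we show in Section \ref{secmoment} that observability from $Q_r$ forces $D_v(\Lambda)\le4ed|v|r$. We have not tried to optimize the exponent.
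\end{remark}

\section{Entire functions and null sequences}\label{secentire}

\subsection{On the separation of the frequencies}

Throughout this section, $0<\rho\le1$ is fixed and
\begin{equation}\label{AB}
B:=4+\lceil4d\log(8e/\rho)\rceil,\qquad A:=3+\lceil2eB/\rho\rceil.
\end{equation}
We have $B\le A\le C\rho^{-2}$, with $C$ depending only on $d$. The next proposition is the core of the work. It removes one difference from the support of a null sequence, at the price of slightly shrinking the cube.

\begin{proposition}\label{key}
Let $\rho<s\le1$, $v\in\Z^d\setminus\{0\}$ and $J\in\N^*$. Let $a\ne0$ be an $s$-null sequence such that
\begin{equation}\label{keyhyp}
\nu_v(\supp a,J)\le\frac{J}{3A^{d+1}}.
\end{equation}
Then there exists an $(s-\rho)$-null sequence $b\ne0$ such that $\supp b\preceq\supp a$ and $\supp b$ is $v$-free.
\end{proposition}

The proof is given in Section \ref{seckey}, after three lemmas.

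\subsection{Auxiliary results}

In Lemma \ref{bio}, we interpolate arbitrary data on a cube of lattice points. In Lemma \ref{doubling}, we select the size of this cube. Lemma \ref{concave} serves to choose the translate of the interpolating function.

\begin{lemma}\label{bio}
Let $N\in\N^*$ satisfy $(4N+1)^d\le e^N$ and let $\Omega_N:=\{y\in\Z^d:|y|\le2N\}$. There exist functions $(F_y)_{y\in\Omega_N}$ in $\BB_\rho$ such that $F_y(y')=\delta_{y,y'}$ for $y,y'\in\Omega_N$. Moreover, if $\max_y|c_y|\le1$, then $F:=\sum_yc_yF_y$ satisfies, for $x\in\R^d$,
\begin{equation}\label{boundsF}
|F(x)|\le e^{(B-3)N},\qquad\text{and}\qquad|F(x)|\le e^{-3N}\quad\text{when }|x|\ge(A-1)N.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma:=\rho/(8N)$. For $z\in\C$ and integers $|k|\le2N$, we define
$$G(z):=\prod_{|k'|\le2N}\sin\big(\sigma(z-k')\big),\qquad
L_k(z):=\frac{\sigma\,G(z)}{G'(k)\sin(\sigma(z-k))}=\prod_{k'\ne k}\frac{\sin(\sigma(z-k'))}{\sin(\sigma(k-k'))}.$$
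Since $\sigma|k-k'|\le1/2$, we have $|\sin(\sigma(k-k'))|\ge\sigma|k-k'|/2$. Also,
$$\prod_{k'\ne k}|k-k'|=(2N+k)!\,(2N-k)!\ge((2N)!)^2\ge(2N/e)^{4N}.$$
Therefore
$$\frac{|G'(k)|}{\sigma}\ge\Big(\frac{\sigma N}{e}\Big)^{4N}=\Big(\frac{\rho}{8e}\Big)^{4N},\qquad
|L_k(z)|\le\Big(\frac{8e}{\rho}\Big)^{4N}e^{\frac\rho2|\Imm z|}.$$
By construction, $L_k(k')=\delta_{k,k'}$ for $|k'|\le2N$.

Next, let
$$W(z):=\bigg(\frac{\sin(\rho z/(2BN))}{\rho z/(2BN)}\bigg)^{BN}.$$
This entire function satisfies $W(0)=1$ and $|W(z)|\le e^{\frac\rho2|\Imm z|}$. For real $x$ with $|x|\ge2eBN/\rho$, we have $|W(x)|\le e^{-BN}$.

We set
$$F_y(z):=\prod_{l=1}^dL_{y_l}(z_l)\,W(z_l-y_l).$$
Then $F_y\in\BB_\rho$ and $F_y(y')=\delta_{y,y'}$. By the choice of $B$, we have $|F_y|\le e^{(B-4)N}$ on $\R^d$. If $|x|\ge(A-1)N$, then $|x-y|\ge(A-3)N\ge2eBN/\rho$, and so $|F_y(x)|\le e^{-4N}$. Summing over the at most $e^N$ points of $\Omega_N$ gives \eqref{boundsF}.
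\end{proof}

\begin{lemma}\label{doubling}
Let $a:\Z^d\to\C$ be nonzero and let
$$X(N):=\{n\in\Z^d:\ |n|\le N,\ |a(n)|\ge e^{-N}\}.$$
There exist arbitrarily large integers $N$ such that $X(N)\ne\emptyset$ and $\#X(AN)\le A^{d+1}\#X(N)$.
\end{lemma}

\begin{proof}
The set $X(N)$ is nonempty for all large $N$. If the inequality failed for all $N\ge N_0$, with $X(N_0)\neq\emptyset$, then $\#X(A^kN_0)\ge A^{k(d+1)}$ for every $k$. For large $k$, this contradicts $\#X(A^kN_0)\le(2A^kN_0+1)^d$.
\end{proof}

\begin{lemma}\label{concave}
Let $N>0$ and $M_0,\dots,M_{J+1}\ge0$ satisfy $M_0,M_{J+1}\le e^{-3N}$ and $\max_jM_j\ge e^{-N}$. There exists $1\le j\le J$ such that $M_j>0$ and
$$M_{j-1}M_{j+1}\le e^{-2N/(J+1)^2}M_j^2.$$
\end{lemma}

\begin{proof}
Let $\gamma:=N/(J+1)^2$ and let $j$ maximize $M_je^{\gamma j^2}$. The maximum is at least $e^{-N}$, while the values at $0$ and $J+1$ are at most $e^{-2N}$. Thus $1\le j\le J$ and $M_j>0$. It remains to multiply the two inequalities $M_{j\pm1}e^{\gamma(j\pm1)^2}\le M_je^{\gamma j^2}$.
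\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{seckey}

\begin{proof}[Proof of Proposition \ref{key}]
We normalize $\|a\|_{\ell^\infty}=1$. Let $N$ be one of the integers given by Lemma \ref{doubling}, large enough that $N\ge(J+1)|v|$ and $(4N+1)^d\le e^N$.

\smallskip\noindent
{\bf 1) Choice of the entire function.} We introduce the finite sets
$$Y:=X(N)+\{v,2v,\dots,Jv\},\qquad Z:=X(AN)+\{0,(J+1)v\}.$$
We have $Y\subseteq\Omega_N$. If $y=n+jv$ with $n\in X(N)$ and $1\le j\le J$, then $n$ is a point of $\supp a$ among $y-Jv,\dots,y-v$. Each $y\in Y$ thus has at most $\nu_v(\supp a,J)$ such representations. By \eqref{keyhyp} and Lemma \ref{doubling},
$$\#Y\ge3A^{d+1}\#X(N)>2\,\#X(AN)\ge\#Z.$$
Consequently, the linear map
$$(c_y)_{y\in Y}\in\C^Y\longmapsto\Big(\sum_{y\in Y}c_yF_y(z)\Big)_{z\in Z}\in\C^Z$$
has a nontrivial kernel. We choose an element of this kernel with $\max_y|c_y|=1$ and set $F:=\sum_{y\in Y}c_yF_y$. Then $F\in\BB_\rho$ satisfies \eqref{boundsF}, and
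\begin{equation}\label{FZ}
F=0\ \text{ on }Z,\qquad\max_{y\in Y}|F(y)|=1.
\end{equation}

\smallskip\noindent
{\bf 2) Choice of the translate.} For $0\le j\le J+1$, let
$$M_j:=\sup_{n\in\Z^d}|a(n)F(n+jv)|.$$
By \eqref{FZ}, there exist $n\in X(N)$ and $1\le j\le J$ with $|F(n+jv)|=1$. Hence $\max_jM_j\ge e^{-N}$.

Now let $j\in\{0,J+1\}$ and $n\in\Z^d$. There are three cases.
\begin{itemize}
\item If $n\in X(AN)$, then $F(n+jv)=0$ by \eqref{FZ}.
\item If $|n|\le AN$ and $n\notin X(AN)$, then $|a(n)F(n+jv)|\le e^{-AN}e^{(B-3)N}\le e^{-3N}$.
\item If $|n|>AN$, then $|n+jv|\ge(A-1)N$, and so $|a(n)F(n+jv)|\le e^{-3N}$.
\end{itemize}
Therefore $M_0,M_{J+1}\le e^{-3N}$. We take $j$ from Lemma \ref{concave} and define
$$b_N(n):=\frac{a(n)F(n+jv)}{M_j},\qquad n\in\Z^d.$$
This sequence is $(s-\rho)$-null by Lemma \ref{stab}. It satisfies $\|b_N\|_{\ell^\infty}=1$ and $\supp b_N\subseteq\supp a$.

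\smallskip\noindent
{\bf 3) Separation.} In the product $b_N(n)b_N(n+v)$, we exchange the two values of $F$. For every $n\in\Z^d$, we obtain
\begin{equation}\label{exchange}
\begin{split}
|b_N(n)b_N(n+v)|&=\frac{\big|a(n)F\big(n+(j+1)v\big)\big|\cdot\big|a(n+v)F\big((n+v)+(j-1)v\big)\big|}{M_j^2}\\
&\le\frac{M_{j+1}M_{j-1}}{M_j^2}\le e^{-2N/(J+1)^2}.
\end{split}
\end{equation}

\smallskip\noindent
{\bf 4) Conclusion.} We choose $m_N\in\Z^d$ such that $|b_N(m_N)|\ge1/2$. We let $N\to\infty$ through the integers of Lemma \ref{doubling}, with $J$ fixed. Along a subsequence, $b_N(\cdot+m_N)$ converges pointwise to a sequence $b$ with $|b(0)|\ge1/2$. By Lemma \ref{stab}, $b$ is $(s-\rho)$-null. By \eqref{exchange}, $b(n)b(n+v)=0$ for every $n$, so $\supp b$ is $v$-free. Finally, every finite subset of $\supp b$ lies in $\supp a-m_N$ for $N$ large in the subsequence. Thus $\supp b\preceq\supp a$.
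\end{proof}

\section{Proof of Theorem \ref{abstract}}\label{secproof}

\subsection{Unique continuation}

We first fix the constants. Let $\chi\in C_c^\infty(Q_{1/4})$ satisfy $\int\chi=1$. Let $R>0$ and let $S\subseteq\Z^d$ be a set containing $0$ whose distinct points are at distance greater than $R$. Then $S$ has at most $(2k+1)^d$ points with $|n|\le kR$. Since $|\widehat\chi(\xi)|\le C|\xi|^{-d-1}$, a dyadic decomposition gives
$$\sum_{n\in S\setminus\{0\}}|\widehat\chi(rn)|\le C\sum_{l\ge0}(2^{l+2}+1)^d(2^lrR)^{-d-1}\le C'(rR)^{-d-1}.$$
We choose $C_d\ge1$ so that
\begin{equation}\label{tail}
\sum_{n\in S\setminus\{0\}}|\widehat\chi(rn)|\le\frac12\qquad\text{when }R=C_d/r.
\end{equation}

Let $v_1,\dots,v_p$ be the vectors of $\Z^d$ with $0<|v|\le C_d/r$, and let $\rho:=r/(4p)$. Since $p\le(3C_d/r)^d$, the number $A$ associated with $\rho$ in \eqref{AB} is at most $Cr^{-2(d+1)}$, with $C$ depending only on $d$. We can therefore choose $c_d>0$ such that
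\begin{equation}\label{cd}
c_d\,r^{2(d+1)^2}\le\frac1{3A^{d+1}},\qquad\forall\,0<r\le1.
\end{equation}

\begin{proposition}\label{UC}
If $a$ is $(r/2)$-null and $\supp a$ satisfies \eqref{sparse}, then $a=0$.
\end{proposition}

\begin{proof}
Assume that $a_0:=a\ne0$. We apply Proposition \ref{key} successively with $v_1,\dots,v_p$. This produces nonzero sequences $a_1,\dots,a_p$ such that $a_l$ is $(r/2-l\rho)$-null, $\supp a_l\preceq\supp a_{l-1}$, and $\supp a_l$ is $v_l$-free. At each step, \eqref{keyhyp} follows from \eqref{sparse}, \eqref{inherit} and \eqref{cd}.

The sequence $b:=a_p$ is $(r/4)$-null. By \eqref{inherit}, its support is $v_l$-free for every $l\le p$. Distinct points of this support are thus at distance greater than $C_d/r$. After a normalization and a translation, we have $\|b\|_{\ell^\infty}=1$ and $|b(0)|>1/2$. We test $b$ against $r^{-d}\chi(\cdot/r)\in C_c^\infty(Q_{r/4})$. By \eqref{tail},
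$$|b(0)|=\Big|\sum_{n\ne0}b(n)\widehat\chi(rn)\Big|\le\frac12,$$
which is a contradiction.
\end{proof}

\subsection{Observability}\label{secobs}

\begin{proof}[Proof of Theorem \ref{abstract}]
The space $L^2_\Lambda$ is invariant under translations and its trigonometric polynomials are dense. We may therefore assume that $x_0=0$ and that $f=\sum_na(n)e^{in\cdot x}$ is a trigonometric polynomial.

\smallskip\noindent
{\bf 1) Estimate of a single coefficient.} We claim that there exists $K_1=K_1(d,r,J)$ such that
\begin{equation}\label{linfty}
\|a\|_{\ell^\infty}\le K_1\|f\|_{L^2(Q_{r/2})}
\end{equation}
whenever $\supp a$ is finite and satisfies \eqref{sparse}.

Otherwise, there exist such polynomials $f_k$, with coefficients $a_k$, for which $\|a_k\|_{\ell^\infty}=1$ and $\|f_k\|_{L^2(Q_{r/2})}\to0$. Translating $a_k$ changes neither $|f_k|$ nor the validity of \eqref{sparse}, so we may assume $|a_k(0)|=1$. A subsequence converges pointwise to some $a_\infty\ne0$. Every finite subset of $\supp a_\infty$ lies in $\supp a_k$ for large $k$, hence $\supp a_\infty$ satisfies \eqref{sparse}. For $\varphi\in C_c^\infty(Q_{r/2})$,
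$$\sum_na_\infty(n)\widehat\varphi(n)=\lim_k\sum_na_k(n)\widehat\varphi(n)=\lim_k\int f_k\,\varphi\,dx=0.$$
Thus $a_\infty$ is $(r/2)$-null, which contradicts Proposition \ref{UC}.

\smallskip\noindent
{\bf 2) Summation.} Fix $\varphi\in C_c^\infty(Q_{r/2})$ with $\int\varphi=1$. For $m\in\Z^d$, let
$$g_m(x):=\int f(x+y)\varphi(y)e^{-im\cdot y}dy=\sum_na(n)\widehat\varphi(n-m)e^{in\cdot x}.$$
The spectrum of $g_m$ lies in $\Lambda$, and its coefficient of index $m$ is $a(m)$. By \eqref{linfty} and Parseval's identity in the variable $y$,
\begin{align*}
\sum_m|a(m)|^2&\le K_1^2\int_{Q_{r/2}}\sum_m|g_m(x)|^2dx
=(2\pi)^dK_1^2\int_{Q_{r/2}}\int_{Q_{r/2}}|f(x+y)\varphi(y)|^2dy\,dx\\
&\le(2\pi)^dK_1^2\|\varphi\|_{L^2}^2\|f\|_{L^2(Q_r)}^2.\qedhere
\end{align*}
\end{proof}

\section{Moment problems on open sets}\label{secmoment}

\begin{proof}[Proof of Theorem \ref{main}]
The map $u\in L^2(\omega)\mapsto\big(\int_\omega ue^{-in\cdot x}dx\big)_{n\in\Lambda}\in\ell^2(\Lambda)$ is bounded. Its adjoint sends $(c_n)$ to the restriction of $\sum_nc_ne^{in\cdot x}$ to $\omega$. A bounded operator between Hilbert spaces is onto exactly when its adjoint is bounded below. Hence points {\bf 2} and {\bf 3} are equivalent.

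Every nonempty open set contains a cube $x_0+Q_r$. Therefore {\bf 1} implies {\bf 2}, by Theorem \ref{abstract} and Remark \ref{commonJ}.

Conversely, assume that $\theta:=D_v(\Lambda)>0$ and let $0<r\le\theta/(4ed|v|)$. For every $J\ge2/\theta$, there exist $m\in\Z^d$ and $E\subseteq\{0,\dots,J-1\}$ such that $\#E\ge\theta J$ and $m+jv\in\Lambda$ for all $j\in E$. With $g$ given by Lemma \ref{small}, we set
\begin{equation}\label{fJ}
f_J(x):=e^{im\cdot x}g(v\cdot x).
\end{equation}
Then $f_J\in L^2_\Lambda$ and $\|f_J\|^2_{L^2(\T^d)}=(2\pi)^d$. On $Q_r$, we have $|v\cdot x|\le\theta/(4e)$, and so $|f_J|\le\sqrt J\,2^{-\theta J/2}$. Letting $J\to\infty$ shows that $\Lambda$ is not observable from $Q_r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AP}]
Let $r_k(J)$ be the largest size of a subset of $\{0,\dots,J-1\}$ with no nonconstant arithmetic progression of length $k$. Szemer\'edi's theorem \cite{Sz} states that $r_k(J)/J\to0$. For the sets $\Lambda$ under consideration, $\nu_v(\Lambda,J)\le r_k(J)$ for every $v$. Thus \eqref{sparse} holds with an integer $J$ depending only on $d$, $r$ and $k$, and Theorem \ref{abstract} applies.
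\end{proof}

\begin{remark}
Theorem \ref{main} contains a gap theorem in several variables. If $D_v(\Lambda)=0$ for every $v$, then a distribution with spectrum in $\Lambda$ which vanishes on a nonempty open set is zero. Indeed, its convolutions with a smooth approximate identity of small support belong to $L^2_\Lambda$ and vanish on a smaller open set.
\end{remark}

\begin{remark}\label{gauss}
Let $\Lambda\subset\Z[i]\simeq\Z^2$ be the set of Gaussian primes and let $v\ne0$. Take finitely many rational primes $q\equiv1\pmod4$ which do not divide $v\bar v$, and a Gaussian prime $\pi_q$ dividing each of them. Since $\Z[i]/(\pi_q)\simeq\Z/q\Z$, the number $m+jv$ is divisible by $\pi_q$ for exactly one class of $j$ modulo $q$. Only four Gaussian primes are divisible by $\pi_q$. The Chinese remainder theorem then gives $D_v(\Lambda)\le\prod_q(1-1/q)$, and this product can be made arbitrarily small. Hence the Gaussian primes are observable from every nonempty open subset of $\T^2$.
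\end{remark}

\section{Dispersive equations on tori}\label{secdisp}

\subsection{Proofs of Theorem \ref{real} and of Theorem \ref{integer}}

The passage from spectral windows to \eqref{obsT} in the next proof is a standard argument; see \cite{BZw,RTTT}.

\begin{proof}[Proof of Theorem \ref{real}]
We write $\|\cdot\|$ for the norm of $L^2(\T^d)$.

\smallskip\noindent
{\bf 1) Sufficiency.} Assume that $D_v(P)=0$ for every $v$, and let $\omega$ contain a cube $x_0+Q_r$. Only finitely many directions appear in \eqref{sparse}. Arguing as in Remark \ref{commonJ}, we find $\delta>0$ and $J$ such that $\Lambda_{\tau,\delta}$ satisfies \eqref{sparse} for every $\tau\in\R$. By Theorem \ref{abstract}, all these sets satisfy \eqref{obs} with the same constant $K$.

Let $\psi_0=\sum_na(n)e^{in\cdot x}$ and $\psi(t):=e^{-itP(D)}\psi_0$. Fix a nonzero $\varphi\in C_c^\infty((0,1))$ and set
$$w_\tau:=\int_\R\varphi(t/T)\psi(t)e^{i\tau t}dt=T\sum_na(n)\,\widehat\varphi\big(T(\tau-P(n))\big)e^{in\cdot x}.$$
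Let $w_\tau'$ be the part of this sum with $n\notin\Lambda_{\tau,\delta}$. Applying \eqref{obs} to $w_\tau-w'_\tau$ gives
\begin{equation}\label{window}
\|w_\tau\|\le K\|w_\tau\|_{L^2(\omega)}+(K+1)\|w_\tau'\|.
\end{equation}
Moreover,
$$\int_\R\|w_\tau\|^2d\tau=T\|\psi_0\|^2\int_\R|\widehat\varphi(\xi)|^2d\xi,\qquad
\int_\R\|w'_\tau\|^2d\tau=T\|\psi_0\|^2\int_{|\xi|>\delta T}|\widehat\varphi(\xi)|^2d\xi,$$
and, by Plancherel's identity,
$$\int_\R\|w_\tau\|_{L^2(\omega)}^2d\tau\le2\pi\|\varphi\|_{L^\infty}^2\|\psi\|^2_{L^2((0,T)\times\omega)}.$$
We take the $L^2(d\tau)$ norm in \eqref{window}. For $T$ large, independently of $\psi_0$, the last term is absorbed by the left-hand side. This proves \eqref{obsT}.

\smallskip\noindent
{\bf 2) Necessity.} Assume that $\theta:=D_v(P)>0$, and let $\omega:=Q_r$ with $r=\theta/(4ed|v|)$. For every $J\ge2/\theta$, there exists $\tau\in\R$ such that $\nu_v(\Lambda_{\tau,1/J},J)\ge\theta J$. The construction \eqref{fJ} yields $f_J\in L^2_{\Lambda_{\tau,1/J}}$ with $\|f_J\|^2=(2\pi)^d$ and $\|f_J\|_{L^2(\omega)}\to0$. In addition,
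$$\|e^{-itP(D)}f_J-e^{-it\tau}f_J\|\le\frac{t}{J}\|f_J\|,\qquad\forall t\ge0.$$
For every fixed $T$, the right-hand side of \eqref{obsT} with $\psi_0=f_J$ therefore tends to zero. Thus \eqref{DE} is not exactly controllable from $\omega$ in any time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integer}]
Since $P$ takes integer values, the free solutions $\psi=e^{-itP(D)}\psi_0$ are exactly the functions of $(x,t)\in\T^{d+1}$ which belong to $L^2_{\Lambda_P}$. They satisfy $\|\psi\|^2_{L^2(\T^{d+1})}=2\pi\|\psi_0\|^2_{L^2(\T^d)}$, and they form a space invariant under time translations. Every nonempty open subset of $\T^{d+1}$ contains a product $\omega\times(t_0,t_0+T)$. Hence \eqref{obsT} holds for all $\omega$ and $T$ if and only if $\Lambda_P$ is observable from every nonempty open subset of $\T^{d+1}$. We conclude by Theorem \ref{main} in dimension $d+1$.
\end{proof}

\subsection{Proof of Corollary \ref{poly} and some applications}

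\begin{proof}[Proof of Corollary \ref{poly}]
Let $k\ge1$ be an upper bound for the degree of $P$, and write
$$q_{m,v}(j):=P(m+jv)=P(m)+\sum_{l=1}^k\frac{j^l}{l!}(v\cdot\nabla)^lP(m).$$

\smallskip\noindent
{\bf 1)} Suppose that the infimum in the statement vanishes for some $v$. For all $J$ and $\delta$, there exists $m$ such that $|q_{m,v}(j)-P(m)|\le\delta$ for $0\le j<J$. Hence $D_v(P)=1$.

Conversely, suppose that $D_v(P)>0$ and fix $J\ge(k+1)/D_v(P)$. For every $\delta>0$, there exist $m$ and $\tau$ such that $|q_{m,v}-\tau|\le\delta$ at $k+1$ points of $\{0,\dots,J-1\}$. By Lagrange interpolation, all the coefficients of $q_{m,v}-\tau$ are bounded by $C(J,k)\delta$. The infimum therefore vanishes. The first point now follows from Theorem \ref{real}.

\smallskip\noindent
{\bf 2)} After rescaling time, we may assume that $P$ has integer coefficients. If some $q_{m,v}$ is affine, with slope $h\in\Z$, then $D_{(v,-h)}(\Lambda_P)=1$. Otherwise, each line of direction $(v,h)$ with $v\ne0$ meets $\Lambda_P$ in at most $k$ points. Each line of direction $(0,h)$ meets it in at most one point. All the directional densities then vanish, and Theorem \ref{integer} gives the claim.
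\end{proof}

\begin{remark}
Let $P$ have degree at least two, and assume that its homogeneous part of highest degree does not vanish on $\Z^d\setminus\{0\}$. Then \eqref{DE} is exactly controllable from every nonempty open set in some time, and in every time when the coefficients are rational. No condition on the Hessian is needed.

For instance, $P(n)=n_1^4+n_2^4$ and $P(n)=n_1^2-2n_2^2$ give controllability from every open set in every time. For $\alpha>0$, the symbol $P(n)=n_1^2-\alpha n_2^2$ gives controllability from every open set in some time if and only if $\sqrt\alpha$ is irrational, with no Diophantine restriction.

Theorem \ref{main} also applies to invariant subspaces. For the Zakharov--Kuznetsov symbol $P(n)=n_1(n_1^2+\dots+n_d^2)$, the part of $\Lambda_P$ where $n_1\ne0$ meets every line in at most three points. Thus \eqref{obsT} holds for all $\omega$ and $T$ on the data with zero mean in $x_1$.

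Some of these particular examples may also be within reach of the earlier sufficient conditions. The contribution of the present work is the equivalence, for arbitrary sets and symbols.
\end{remark}

\appendix
\section{Appendix: Trigonometric polynomials which are small on an interval}\label{app}

The following lemma is an elementary form of the classical necessary density condition in one variable \cite{Beu,K57,Lan}. We include its proof for the reader's convenience.

\begin{lemma}\label{small}
Let $0<\theta\le1$ and $E\subseteq\{0,\dots,J-1\}$ satisfy $\#E\ge\theta J\ge2$. There exists $g(s)=\sum_{j\in E}c_je^{ijs}$ with $\sum_j|c_j|^2=1$ such that
$$|g(s)|\le\sqrt J\,2^{-\theta J/2},\qquad\forall\,|s|\le\frac{\theta}{4e}.$$
\end{lemma}

\begin{proof}
Let $k:=\#E-1\ge\theta J/2$. The conditions $g(0)=\dots=g^{(k-1)}(0)=0$ are $k$ linear equations in $k+1$ unknowns, so they have a normalized solution. The Cauchy--Schwarz inequality gives $|g^{(k)}|\le J^k\sqrt J$ on $\R$. For $|s|\le\theta/(4e)$, Taylor's formula yields
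$$|g(s)|\le\sqrt J\,\frac{(J|s|)^k}{k!}\le\sqrt J\Big(\frac{eJ|s|}{k}\Big)^k\le\sqrt J\,2^{-k}.\qedhere$$
\end{proof}

\end{document}
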